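\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\M}{\mathcal M}
\newcommand{\LL}{\mathcal L}
\newcommand{\DD}{\mathcal D}
\newcommand{\NN}{\mathcal N}
\newcommand{\ep}{\epsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Resonance free strips for convex obstacles]
{Resonance free strips for several convex obstacles without the pressure condition}
\author{Claude}
\date{Autonomous unpublished manuscript}

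\begin{abstract}
Let $R_\chi(z)$ be the cut-off Dirichlet resolvent outside several strictly convex obstacles in $\R^N$ satisfying the no-eclipse condition, and let $s_0$ be the abscissa of absolute convergence of the dynamical zeta function. Assuming only that the local unstable manifolds of the billiard depend on the base point in a Lipschitz way, we continue $R_\chi(z)$ analytically, with polynomial bounds, to a region $\Im z<-\sigma_1$, $|\Re z|\ge J$, with $\sigma_1<\min\{s_0,0\}$. Nothing is assumed about the sign of $s_0$ or about Ruelle operators. We also obtain a resonance free strip when one unstable direction dominates the others. The results apply to open sets of obstacles with $s_0>0$ in every dimension.
\end{abstract}

\maketitle

\section{Introduction}

Let $K_1,\dots,K_{\kappa_0}$, $\kappa_0\ge3$, be disjoint compact convex bodies in $\R^N$, $N\ge2$, whose boundaries $\Gamma_i$ are smooth and have positive principal curvatures. Put $K=\bigcup K_i$, $\Gamma=\partial K$ and $\Omega=\R^N\setminus K$. We always assume Ikawa's condition
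\[
{\rm (H)}\qquad K_l\cap{\rm conv}(K_i\cup K_j)=\emptyset\quad\text{whenever } l\notin\{i,j\}.
\]
The trapped set $\Lambda\subset T^*\Gamma$ of the billiard ball map $B$ is then a hyperbolic Cantor set. For a primitive periodic ray $\gamma$ let $T_\gamma$ be its length, $m_\gamma$ its number of reflections and $e^{-2\delta_\gamma}$ its unstable Jacobian. Denote by $s_0$ the abscissa of absolute convergence of the \emph{dynamical zeta function}
\[
Z(s)=\sum_{m\ge1}\frac1m\sum_\gamma(-1)^{mm_\gamma}e^{m(-sT_\gamma+\delta_\gamma)} .
\]
The inequality $s_0<0$ is known as the \emph{pressure condition}.

Let $\chi\in C_0^\infty(\R^N)$ equal $1$ near $K$. The \emph{cut-off resolvent} $R_\chi(z)=\chi(-\Delta_D-z^2)^{-1}\chi$ of the Dirichlet Laplacian is analytic for $\Im z<0$ and continues meromorphically across the real axis. We say that $(G_\sigma)$ holds if, for some $J,C,m$, it has no poles and satisfies
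\begin{equation}\label{G}
\|R_\chi(z)\|_{L^2(\Omega)\to L^2(\Omega)}\le C|z|^m\qquad\text{for }\ \Im z<-\sigma,\ |\Re z|\ge J .
\end{equation}
The statement one would like to have is the following.

\medskip\noindent
{\bf Conjecture.} \emph{Under {\rm(H)}, $(G_{\sigma_1})$ holds for some $\sigma_1<\min\{s_0,0\}$.}
\medskip

For $s_0\ge0$ this is the obstacle case of Zworski's conjecture \cite[Conjecture 3]{Z}. Under the pressure condition, strips of any width less than $-s_0$ go back to Ikawa \cite{I}; see also \cite{Bu,NZ}. Petkov and Stoyanov crossed the line $\Im z=-s_0$ under the hypothesis

\medskip\noindent
(L) \emph{The map $\Lambda\ni\rho\mapsto W^u_\ep(\rho)$ is Lipschitz.}

\begin{thm}[\cite{PS}]
Assume {\rm(L)}, $s_0<0$, and the Dolgopyat type estimates \cite[(3.3)]{PS}. Then $(G_{\sigma_1})$ holds for some $\sigma_1<s_0$.
\end{thm}

Condition (L) holds when $N=2$. More generally (see \cite{Ha}), it follows from the pinching condition
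\begin{equation}\label{pinch}
\|dB^n|_{E^u(\rho)}\|\,\|(dB^n|_{E^u(\rho)})^{-1}\|^2\le C\theta^n,\qquad \rho\in\Lambda,\ n\ge0,
\end{equation}
with $\theta<1$. The Dolgopyat type estimates were known for $N=2$ and for pinched billiards \cite{St}.

The pressure condition was first removed by Bourgain and Dyatlov \cite{BD}, for hyperbolic surfaces, by means of the fractal uncertainty principle. Vacossin carried this over to planar obstacles.

\begin{thm}[\cite{V1,V2}]
If $N=2$, then $(G_{\sigma_1})$ holds for some $\sigma_1<0$.
\end{thm}

For $N\ge3$ the billiard is not conformal on its unstable manifolds, and the higher dimensional uncertainty principles of \cite{BLT,C} do not apply directly. Jin, Zhang and Zhang \cite{JZZ} point out this difficulty and obtain a gap for a linear model, the anisotropic baker's map. We know of no earlier result giving a resonance free strip for obstacles with $N\ge3$ and $s_0\ge0$.

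Besides (L) we consider the condition

\medskip\noindent
(D) \emph{There is a continuous invariant splitting $E^u=E^{uu}\oplus E^{cu}$ over $\Lambda$ with $\dim E^{uu}=1$ and $\|dB^n|_{E^{cu}(\rho)}\|\le C\theta^n\|dB^n|_{E^{uu}(\rho)}\|$, where $\theta<1$.}
\medskip

Our main result is

\begin{thm}\label{main}
Let $N\ge2$ and assume {\rm(H)}.

{\rm(a)} If {\rm(L)} holds, then $(G_{\sigma_1})$ holds for some $\sigma_1<\min\{s_0,0\}$.

{\rm(b)} If {\rm(D)} holds, then $(G_{\sigma_1})$ holds for some $\sigma_1<0$.
\end{thm}

Part (a) removes two of the three hypotheses of Theorem 1, and each part contains Theorem 2. In Appendix B we exhibit open sets of obstacles with $s_0>0$ satisfying (D) in every dimension, and satisfying (L) in $\R^3$. For odd $N$, the bound \eqref{G} gives exponential decay of the local energy with a finite loss of derivatives, as in \cite[Corollary 1]{PS}.

We do not prove the Conjecture in full. Without (L), two unstable manifolds may be much closer at one point than at another, and the estimate \eqref{par} below, on which the proof of (a) rests, fails. If (D) fails as well, we obtain nothing new.

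Here are the main steps. In Sect.~3 we show that if the theorem is false, then a boundary operator has a quasimode $f$, which is a sum of WKB states carried by unstable manifolds. Sect.~4 draws two geometric consequences from (L): the temporal distance is non-degenerate at every scale, and the unstable lamination is porous. The first uses time reversal, as does Stoyanov's non-integrability result \cite{St}. It is the input for Sect.~5, where the case $s_0\le0$ is settled by Dolgopyat's method \cite{D}, arranged as an induction on scales in the manner of Dyatlov and Jin \cite{DJ}.

The case $s_0>0$ occupies Sects.~6--7. As in \cite{BD}, the mechanism is unique continuation. We first prove that $f$ concentrates within one wavelength of the unstable lamination. Dividing $f$ by a well chosen WKB state and passing to the limit, we get a non-zero distribution with totally disconnected support. An isolated piece of it has a Fourier transform which is exponentially small in the pores of the lamination, and this makes its logarithmic integral diverge. The last step is the idea behind Beurling's gap theorem (see \cite{Ko}). It needs neither porosity along lines nor a Beurling--Malliavin multiplier.

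Part (b) is proved in Sect.~8, which can be read right after Sect.~3. There we apply the theorem of \cite{BD} along the fastest direction, an idea taken from the work of Dyatlov and J\'ez\'equel \cite{DJe} on quantum cat maps.

\section{Preliminaries}

We collect standard facts about the billiard; see \cite{I,Bu} and \cite[Sect.~2 and Appendix A]{PS}. Put $d=N-1$ and $\la t\ra=1+|t|$. The constants $C,c>0$, $\lambda>1$ and $\theta\in(0,1)$ may change from line to line.

Let $\Sigma$ be the set of sequences $w=(w_0,w_1,\dots)$ in $\{1,\dots,\kappa_0\}$ with $w_i\ne w_{i+1}$. Let $\sigma$ be the shift, and $[p]$ the set of sequences beginning with the word $p$. A function on $\Sigma$ is \emph{$\theta$-Lipschitz} if it varies by $O(\theta^{|p|})$ on each $[p]$. We use $\Sigma$ for both pasts and futures, reading outwards from the present obstacle $K_{w_0}$.

To $w\in\Sigma$ corresponds the phase $\psi_w$ of the wave reaching $K_{w_0}$ from $K_{w_1},K_{w_2},\dots$. It is smooth and convex near $K_{w_0}$, and we normalize it by $\min_{K_{w_0}}\psi_w=0$. For a number $\ell(w)$ we have
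\begin{equation}\label{rec}
\psi_w(x)+\ell(w)=\min_{y\in K_{w_1}}\big(|x-y|+\psi_{\sigma w}(y)\big).
\end{equation}
The minimum is attained, non-degenerately, at the previous reflection point $g_w(x)\in\Gamma_{w_1}$. From now on $\psi_w$ and $g_w$ are restricted to $\Gamma_{w_0}$. With $g^n_w=g_{\sigma^{n-1}w}\circ\dots\circ g_w$, we have for all $m$
\begin{equation}\label{contr}
\|\psi_w\|_{C^m}\le C_m,\qquad \|dg_w^n\|_{C^m}\le C_m\theta^n,\qquad \|\psi_w-\psi_{w'}\|_{C^m}\le C_m\theta^n,
\end{equation}
the last when $w,w'$ share $n$ letters. Up to an additive constant, the last bound also holds with $\psi_{w'}$ replaced by the phase of a spherical wave emitted near $K_{w_n}$ and reflected along $w$.

For $w_0=u_0$ set
\[
\LL(w,u)=\min_{\Gamma_{w_0}}(\psi_w+\psi_u)=\LL(u,w).
\]
The minimum is attained at the reflection point $x(w,u)$ of the trapped ray with past $w$ and future $u$, and the Hessian $Q$ there is uniformly positive definite. This identifies $\Lambda$ with the set of pairs $(w,u)$. We have $B(w,u)=(u_1w,\sigma u)$, $x(B(w,u))=g_u(x(w,u))$, and by \eqref{rec}
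\begin{equation}\label{coc}
\LL(u_1w,\sigma u)=\LL(w,u)+\ell(u)-\ell(u_1w).
\end{equation}
Near $\Lambda$, the unstable manifolds are the graphs of the $d\psi_w$ and the stable ones are the graphs of the $-d\psi_u$. We call their unions $\Lambda^+$ and $\Lambda^-$.

If $\delta=\psi_{w'}-\psi_w$ tends to $0$ in $C^2$, then with $x=x(w,u)$,
\begin{equation}\label{var}
\begin{split}
x(w',u)-x&=-Q^{-1}d\delta(x)+o(|d\delta(x)|),\\
\LL(w',u)-\LL(w,u)&=\delta(x)+O(\|\delta\|_{C^1}^2).
\end{split}
\end{equation}
So $|d\delta(x)|$ is comparable to the distance between the points $(w,u)$ and $(w',u)$ of $\Lambda$. They lie on one stable manifold, and $B^n$ multiplies this distance by a factor in $[c\lambda^{-n},C\theta^n]$.

Let $X_w=\{x(w,u):u_0=w_0\}$. Near $X_w$ the map $g_w$ is a local diffeomorphism, uniformly in $w$, and a point near $X_w$ which $g^n_w$ maps into $X_{\sigma^nw}$ belongs to $X_w$. The sets $X_w$ are totally disconnected and depend continuously on $w$. By compactness:

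\medskip\noindent
(T) \emph{For each $\ep>0$ there is $c>0$ such that, for all $w$, every curve in $\Gamma_{w_0}$ of diameter $\ge\ep$ has a point at distance $\ge c$ from $X_w$.}
\medskip

In view of \eqref{var}, (L) implies that for some $\ep_0>0$, all $x\in X_w$ and all $w'$ close to $w$,
\begin{equation}\label{L}
\sup_{|y-x|\le\ep_0}|d(\psi_{w'}-\psi_w)(y)|\le C|d(\psi_{w'}-\psi_w)(x)| .
\end{equation}
This is the only form in which (L) is used.

\section{Reduction to the boundary and asymptotic solutions}

Put $s=iz=\tau-i/h$, with $\tau$ bounded and $h\to0^+$. The other sign of $\Im s$ follows by complex conjugation. Let $H_j(s)$ be the outgoing Poisson operator of $\Delta-s^2$ outside the single obstacle $K_j$. Define $\M$ on $L^2(\Gamma)$ by $\M_{jj}=0$ and $\M_{ij}F=-(H_jF)|_{\Gamma_i}$. For a word $p$ put $\M_p=\M_{p_0p_1}\M_{p_1p_2}\cdots$. We use the following known facts (\cite[Appendix II]{G}, \cite[Sect.~4]{I}, \cite[Sect.~6]{NSZ}).

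\begin{prop}\label{fio}
{\rm(a)} $H_j:L^2(\Gamma_j)\to L^2_{\rm loc}$ is analytic in $s$ and bounded by a power of $1/h$. So is the compact operator $\M$.

{\rm(b)} Modulo $O(h^\infty)$, $\M_{ij}$ moves semiclassical wave front only from points $(y,\eta)$ with $|\eta|\le1$ to the points $x\in\Gamma_i$ on the outgoing half-line issued from $(y,\eta)$, with the corresponding covector.

{\rm(c)} Where $|\eta|<1$, $\M_{ij}$ is a Fourier integral operator with phase $|x-y|$ and amplitude given by geometrical optics. If the half-line makes angles $\alpha_y,\alpha_x<\pi/2$ with the normals, its principal symbol has modulus $e^{-\tau|x-y|}(\cos\alpha_y/\cos\alpha_x)^{1/2}$.
\end{prop}

By (H), wave front which arrives at $x$ and then leaves towards another obstacle undergoes a uniformly transversal reflection at $x$. So glancing and shadow points can be cut out between any two factors $\M$. In particular $\|\M^n\|\le h^{-C}C^n$.

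\begin{lem}\label{wkb}
There are functions $E_w>0$ on $\Gamma_{w_0}$ and numbers $\omega(w)$, with $\log E_w$ (in each $C^m$) and $\omega$ bounded and $\theta$-Lipschitz, such that the topological pressure of $-s_0\ell+\omega$ is zero and the following holds. Put
\[
\Psi_w=E_we^{-s\psi_w},\qquad c_n(w)=(-1)^n\exp\sum_{k<n}(-s\ell+\omega)(\sigma^kw).
\]
Let $R>0$, $n=O(\log\frac1h)$ and $p=(w_0,\dots,w_n)$.

{\rm(a)} For some $m_R$,
\[
\M_p(b\Psi_{\sigma^nw})=c_n(w)(b\circ g^n_w+r)\Psi_w+O(h^R\|b\|_{C^{m_R}}),
\]
where $\|r\|_{C^m}\le C_{m,R}h^{1/2}\|b\|_{C^{m+m_R}}$, and $r=0$ if $b$ vanishes near the range of $g^n_w$.

{\rm(b)} If $\theta^n\le h$, then $\M_pF=b\Psi_w+O(h^R\|F\|)$ for each $F\in L^2$, where $\|b\|_{C^m}\le C_{m,R}h^{-C}\|F\|$ and $C$ is independent of $m,R$.
\end{lem}

\begin{proof}
By Proposition \ref{fio} and stationary phase, $\M_{w_0w_1}(be^{-s\psi_{\sigma w}})$ has the expansion
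\[
-e^{-s(\psi_w+\ell(w))}a_w\Big(b\circ g_w+\sum_{k\ge1}h^k\sum_{|\alpha|\le2k}c_{w,k,\alpha}\,(\partial^\alpha b)\circ g_w\Big),
\]
with uniformly smooth coefficients. Here $a_w>0$ is the solution of the first transport equation. Let $x_w$ be the zero of $\psi_w$ and put
\[
E_w(x)=\prod_{k\ge0}a_{\sigma^kw}(g^k_wx)/a_{\sigma^kw}(g^k_wx_w).
\]
Then $a_w\cdot(E_{\sigma w}\circ g_w)/E_w$ is a constant, which we call $e^{\omega(w)}$. The regularity in $w$ follows from \eqref{contr}. Along a periodic ray, $\ell$ and $\omega$ sum to $T_\gamma$ and $\delta_\gamma$, which gives the claim on the pressure.

Relative to the states $\Psi_w$, the leading term is $c_1(w)\,b\circ g_w$. The operators $b\mapsto b\circ g^n_w$ are uniformly bounded on each $C^m$. Hence after $n$ steps the term of order $h^k$ is $O(n^kh^k|c_n(w)|)$. The remainders are amplified by at most $h^{-C}C^n$. This proves (a).

By Green's formula, away from $K_j$ the function $H_jF$ is a superposition, of polynomially bounded mass, of spherical waves emitted near $K_j$. Propagate them in the same way. By \eqref{contr}, the final phases differ from $\psi_w$ by a constant and by $O(h)$ in each $C^m$, and this difference can be put in the amplitude. This proves (b).
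\end{proof}

With $S_0$ the free outgoing resolvent and $H=\sum H_j$, we have
\[
(\Delta_D-s^2)^{-1}G=S_0G-H(I-\M)^{-1}\big((S_0G)|_\Gamma\big).
\]
Since $\M$ is compact, a bound $\|(I-\M)f\|\ge h^k\|f\|$ for all $f$ gives $\|R_\chi\|\le h^{-k-C}$. For $\tau\ge c>0$, \eqref{G} follows from the spectral theorem. So \textbf{if Theorem \ref{main} fails, then along a sequence $h\to0$ there are $\tau=\tau(h)\le o(1)$ and $f=f(h)\neq0$ with}
\begin{equation}\label{qm}
f=\M f+O(h^\infty)\|f\| .
\end{equation}
In case (a) we have $\tau\ge\min\{s_0,0\}-o(1)$, and in case (b) $\tau\to0$. We assume this from now on, and pass to subsequences freely.

Put $f_p=\M_pf$. Iterating \eqref{qm} and using Lemma \ref{wkb}(b), we get for a fixed word $p$ and each $R$
\begin{equation}\label{sup}
f_p=\sum_{w\in[p]}b^0_w\Psi_w+O(h^R)\|f\|,\qquad \sum\|b^0_w\|_{C^m}\le C_{m,R}h^{-C}\|f\| ,
\end{equation}
with finitely many terms and $C$ independent of $m,R$.

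Let $V$ be a small neighborhood of $\Lambda$. Let $A$ be a self-adjoint quantization of a symbol $a\in C_0^\infty(V;[0,1])$ equal to $1$ near $\Lambda$. For large $L$, a ray with $2L$ reflections passes through $\{a=1\}$ at its middle, so $f=\M^LA\M^Lf+O(h^\infty)\|f\|$. We may therefore normalize
\[
\|Af\|=1,\qquad \|f\|\le h^{-C}.
\]

\begin{lem}\label{meas}
If $\tau\to0$, then $f$ is microlocally bounded in $V$, and its semiclassical measure there is supported in $\Lambda$.
\end{lem}

\begin{proof}
By \eqref{sup}, the wave front set of $f$ in $V$ lies in $\Lambda^+$. Backward orbits in $\Lambda^+$ enter $\{a=1\}$, so Proposition \ref{fio}(c) gives boundedness along them. It also shows that the measure, multiplied by $\cos\alpha$, is $B$-invariant. If $E\subset V\cap\Lambda^+\setminus\Lambda$ is compact, the sets $B^{-n}E$ approach $\Lambda$ without meeting it. Infinitely many of them are pairwise disjoint, so $E$ has measure zero.
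\end{proof}

\section{Estimates for the phase functions}

In Sects.~4--7 we assume (L). Put $\dist(w,w')=\|\psi_w-\psi_{w'}\|_{C^1}$ if $w_0=w_0'$, and $\dist(w,w')=\infty$ otherwise.

\begin{lem}\label{parallel}
There are $n_0$ and, for each word $p$ of length $n_0$, a neighborhood $U_p$ of $X_p=\bigcup_{w\in[p]}X_w$, such that for $w,w'\in[p]$ and all $m$
\begin{equation}\label{par}
\|\psi_w-\psi_{w'}\|_{C^m}\le C_m\inf_{U_p}|d(\psi_w-\psi_{w'})| .
\end{equation}
If $w\neq w'$ share $n+1$ letters, then
\begin{equation}\label{dist}
c\lambda^{-n}\le\dist(w,w')/\dist(\sigma^nw,\sigma^nw')\le C\theta^n .
\end{equation}
\end{lem}

\begin{proof}
Take $m$ with $\theta^m\lambda<1$, and then a large $L$. Fix a future $u$. Let $\delta_n$ be the difference of the phases of the pasts of $B^n(w',u)$ and $B^n(w,u)$, and let $x_n=x(B^n(w,u))$. Apply \eqref{rec} $L$ times to $\psi_w+t\delta_0$ and differentiate in $t$. This gives
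\begin{equation}\label{lin}
\delta_L=\int_0^1\delta_0\circ g^{L,t}\,dt+{\rm const},
\end{equation}
where $g^{L,t}$ tends to the corresponding map $g^L$ in $C^m$ as $w'\to w$. Suppose $w,w'$ share $n_1=n_1(m,L)$ letters, with $n_1$ large. Then the range of $g^{L,t}$ lies in the ball $O=\{|y-x_0|\le\ep_0\}$, and
\[
\|d\delta_L\|_{C^{m-1}}\le C_m\theta^{mL}\|d\delta_0\|_{C^{m-1}}+C_m\|d\delta_0\|_{C^{m-2}(O)} .
\]
Interpolate the last norm between $C^{m-1}(O)$ and $C^0(O)$ and use \eqref{L}. Since $|d\delta_L(x_L)|\ge c\lambda^{-L}|d\delta_0(x_0)|$, the ratio $\varrho_n=\|d\delta_n\|_{C^{m-1}}/|d\delta_n(x_n)|$ satisfies $\varrho_L\le\varrho_0/2+C_{m,L}$. It is bounded for pairs sharing at most $n_1+L$ letters, hence for all pairs.

The bound on second derivatives lets us replace $x_0$ by any point in a fixed neighborhood of $X_w$. Also, $\delta_0$ vanishes somewhere by our normalization. This proves \eqref{par}, and \eqref{dist} follows from the remark after \eqref{var}.
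\end{proof}

Let $\DD(w)$ be the cone of all $C^\infty$ limits, modulo constants, of $(\psi_{w'_n}-\psi_{w_n})/t_n$, where $w_n,w_n'\to w$ in $\Sigma$ and $t_n>0$. These cones form a closed family as $w$ varies. By \eqref{par},
\begin{equation}\label{tight}
\|d\phi\|_{C^m}\le C_m|d\phi(x)|,\qquad\phi\in\DD(w),\ x\in X_w .
\end{equation}
By \eqref{lin}, $\DD(\sigma w)\circ g_w\subset\DD(w)$. Conversely, \eqref{dist} and a diagonal argument give, for each $\phi\in\DD(w)$, functions $\phi^{(n)}\in\DD(\sigma^nw)$ with
\begin{equation}\label{past}
\phi^{(0)}=\phi,\qquad\phi^{(n)}=\phi^{(n+1)}\circ g_{\sigma^nw},\qquad\|d\phi^{(n)}\|_{C^m}\le C_m\lambda^n\|d\phi\|_{C^0}.
\end{equation}

Define the \emph{temporal distance}
\[
\Theta(w,w';u,u')=\LL(w,u)-\LL(w',u)-\LL(w,u')+\LL(w',u').
\]
For words $p,q$ with the same first letter, let $D(p,q)$ be the maximum of $|\Theta|$ over $w,w'\in[p]$ and $u,u'\in[q]$.

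\begin{lem}\label{temp}
We have $D(p,q)>0$. Appending $n$ letters to $p$ or to $q$ multiplies $D(p,q)$ by a factor in $[c\lambda^{-n},C\theta^n]$.
\end{lem}

\begin{proof}
We first show that a non-zero $\phi=\lim(\psi_{w'_n}-\psi_{w_n})/t_n\in\DD(w)$ is not constant on $X_w$. Use $w_n,w'_n$ as \emph{futures}. The points $x(w,w_n)$ and $x(w,w_n')$ lie in $X_w$ and tend to $x=x(w,w)$. By \eqref{var} and \eqref{tight},
\[
\phi(x(w,w'_n))-\phi(x(w,w_n))=-t_n\big(\la Q^{-1}d\phi(x),d\phi(x)\ra+o(1)\big)\ne0 .
\]
By compactness, the oscillation of $\psi_{w'}-\psi_w$ on $X_w$ is therefore at least $c\dist(w,w')$ when this distance is small. The second formula in \eqref{var} now gives $D(W,(W_0))\asymp\diam[W]$ for long words $W$, and hence for all words.

By \eqref{coc}, $D(p,q)=D(W,(W_0))$, where $W$ is $q$ read backwards and continued by $p$. So the claim about $q$ follows from \eqref{dist}. The claim about $p$ follows because $D(p,q)=D(q,p)$.
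\end{proof}

\begin{lem}\label{por}
There is $\nu>0$ such that for $w\in[p]$, $|p|=n_0$, $x\in X_w$ and $0<r<\nu$, the ball of radius $r$ about $d\psi_w(x)$ contains a ball of radius $\nu r$ disjoint from $\{d\psi_{w'}(x):w'\in[p]\}$.
\end{lem}

\begin{proof}
Suppose not. Then there are $(w_n,x_n)\to(w,x)$ and $r_n\to0$ such that the covectors $d\psi_{w'}(x_n)$ are $r_n/n$-dense in the ball of radius $r_n$ about $d\psi_{w_n}(x_n)$.

\emph{Step 1.} Call $(w,u)\in\Lambda$ \emph{full} if every covector at $x(w,u)$ is the differential of some $\phi\in\DD(w)$. Taking limits of $(\psi_{w'}-\psi_{w_n})/r_n$, we get $\phi_\eta\in\DD(w)$, $|\eta|\le1$, with $d\phi_\eta(x)=\eta$ and $\|d\phi_\eta-d\phi_{\eta'}\|_{C^1}\le C|\eta-\eta'|$. For $x'$ near $x$, the map $\eta\mapsto d\phi_\eta(x')-\eta$ is $\frac12$-Lipschitz and vanishes at $0$. So the covectors $d\phi_\eta(x')$ cover a neighborhood of $0$, and $(w,u)$ is full for all $u$ in some cylinder. The forward orbits of these points are dense in $\Lambda$. Fullness is a closed, forward invariant property, so every point is full.

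\emph{Step 2.} We deduce that all sets $X_w$ are uniformly porous. Let $x=x(w,u)$. Let $w'$ and $x'$ be the past and the reflection point of $B^n(w,u)$, and put $G=g^n_{w'}$. Choose orthonormal covectors $e_i$ at $x$ and $e'_i$ at $x'$ with $G^*e_i=\mu_ie_i'$ and $0<\mu_1\le\dots\le\mu_d$. Given a small $r$, we can choose $n$ so that $\mu_1\asymp r$.

Take $\phi_i\in\DD(w)$ with $d\phi_i(x)=e_i$, and put $\phi'_i=\mu_i^{-1}\phi_i\circ G\in\DD(w')$. By \eqref{tight}, $(\phi_i)$ and $(\phi'_i)$ are uniformly bi-Lipschitz coordinates on balls of fixed radius about $x$ and $x'$. In them $G={\rm diag}(\mu_i)$. By (T), the first coordinate axis contains the center of a ball of radius $c$ which misses $X_{w'}$. Its image contains a ball of radius $c'r$ which misses $X_w$ and lies within $Cr$ of $x$.

\emph{Step 3.} Iterating porosity, we find $\kappa>0$ such that an $r/n$-separated subset of $X_u$ of diameter $O(r)$ has $O(n^{d-\kappa})$ points. By \eqref{var} and \eqref{par}, the map $d\psi_{w'}(x_n)\mapsto x(w',u)\in X_u$ is uniformly bi-Lipschitz. Our assumption thus produces such a subset with $cn^d$ points, a contradiction.
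\end{proof}

\section{Dolgopyat type estimates and the case $s_0\le0$}

\begin{prop}\label{dol}
There is $C_0$ with the following property. Let $\mu,\mu'$ be probability measures on a one-letter cylinder $[j]$, for which each cylinder of length at most $C_0\log\frac1h$ has at least $c_0>0$ times the measure of its parent. Let $|F|\le1$, and let $a(w,u)$ be bounded and $\theta$-Lipschitz in $w$, uniformly in $u$. Then, for some $\beta=\beta(c_0)>0$,
\[
\int\Big|\int e^{i\LL(w,u)/h}a(w,u)F(w)\,d\mu(w)\Big|\,d\mu'(u)\le Ch^\beta .
\]
\end{prop}

\begin{proof}
We take $\eta$ small and then $L$ large. For a function $a$ on $[p]$, let $[a]_p$ be the least constant such that $a$ varies by at most $[a]_p\theta^k$ on each subcylinder of length $|p|+k$. Define the algebra norm $\|a\|_p=\sup|a|+\eta^{-1}[a]_p$. With $\E_p$ the $\mu$-average over $[p]$, put
\[
T(p,u)=\sup_{\|a\|_p\le1}\big|\E_p(e^{i\LL(\cdot,u)/h}aF)\big|\le1,\qquad z(p,u)=\E_p(e^{i\LL(\cdot,u)/h}F).
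\]
Below $p'$ runs over the extensions of $p$ by $L$ letters, and $\E$ is the conditional average over $p'$. Since $\|a\|_{p'}\le\|a\|_p$, we always have $T(p,u)^2\le\E\,T(p',u)^2$.

Suppose $D(p,(j))>h$, and let $q$ be a minimal word with $D(p,q)\le h$. By Lemma \ref{temp} there are $w^1,w^2\in[p]$ and $u^1,u^2\in[q]$ with $c_1h\le|\Theta(w^1,w^2;u^1,u^2)|\le h$. Let $q^i$ be the extension of $q$ by the next $L$ letters of $u^i$. We claim that for $i=1$ or $i=2$,
\begin{equation}\label{gain}
T(p,u)^2\le(1-\eta^2c_0^L)\,\E\,T(p',u)^2\quad\text{for all }u\in[q^i].
\end{equation}

Suppose the inequality fails at $u$, and put $T_*=\max_{p'}T(p',u)$. Choose $a$ witnessing the failure and put $\zeta(p')=\E_{p'}(e^{i\LL(\cdot,u)/h}aF)$. Then $|\zeta(p')|\le T(p',u)$ and
\[
\E|\zeta-\E\zeta|^2+\E\big(T(p',u)^2-|\zeta|^2\big)<\eta^2c_0^LT_*^2 .
\]
So $|\zeta(p')-\E\zeta|\le\eta T_*$ for all $p'$, and $|\E\zeta|\ge T_*/2$. As $\|a-a(w^1)\|_{p'}\le2\eta$, we have $\zeta(p')=a(w^1)z(p',u)+O(\eta T_*)$. Since $|z(p',u)|\le T_*$, it follows that the numbers $z(p',u)$ have modulus at least $T_*/3$ and agree up to $O(\eta T_*)$.

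Now let $u,u'\in[q]$ and $w\in[p']$. By Lemma \ref{temp}, the function $e^{i(\LL(\cdot,u')-\LL(\cdot,u))/h}$ differs from its value at $w$ by at most $C\theta^L/\eta\le\eta$ in the norm $\|\cdot\|_{p'}$. Hence
\[
z(p',u')=e^{i(\LL(w,u')-\LL(w,u))/h}z(p',u)+O(\eta\,T(p',u)).
\]
If the inequality failed at both $u\in[q^1]$ and $u'\in[q^2]$, then taking $w=w^1,w^2$ would give $e^{i\Theta(w^1,w^2;u,u')/h}=1+O(\eta)$. But this $\Theta$ is within $C\theta^Lh$ of $\Theta(w^1,w^2;u^1,u^2)$. For $\eta\ll c_1$ this is a contradiction, and \eqref{gain} follows.

Fix a large multiple $L'$ of $L$. Let $p_k$ be the beginning of $w$ of length $1+kL'$, for $k\le k_0=[c\log\frac1h]$, with $c$ so small that $D(p_k,(j))>h$. Let $q_k$ be the shortest beginning of $u$ with $D(p_k,q_k)\le h$. Lemma \ref{temp} gives $|q_k|+L\le C_0\log\frac1h$ and $|q_{k+1}|\le|q_k|-L$. Put $\chi_k(w,u)=1-\eta^2c_0^L$ if $u$ continues $q_k$ by the word selected in \eqref{gain}, and $\chi_k=1$ otherwise. Iteration yields
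\[
T((j),u)^2\le\int\prod_k\chi_k(w,u)\,d\mu(w).
\]
For fixed $w$, the $|q_k|$ are stopping times for $u$, at least $L$ apart. At each of them the selected continuation has conditional probability at least $c_0^L$. Hence $\int T((j),u)^2d\mu'\le(1-\eta^2c_0^{2L})^{k_0}\le Ch^{2\beta}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(a)} for $s_0\le0$]
Let $n=[C_1\log\frac1h]$, with $C_1>C_0$ so large that $\theta^n\le h^2$. Since $\tau\ge s_0-o(1)$, we have $\sum_{\sigma^{2n}w=w^0}|c_{2n}(w)|\le h^{-o(1)}$. We claim that for some $\beta'>0$ and all $m,R$ there is $m'$ with
\begin{equation}\label{step}
\M^{2n}(b\Psi_{w^0})=\sum b'_w\Psi_w+O(h^R\|b\|_{C^{m'}}),\qquad\sum\|b'_w\|_{C^m}\le Ch^{\beta'}\|b\|_{C^{m'}}.
\end{equation}

Apply Lemma \ref{wkb}(a). The terms $r$ are acceptable in \eqref{step}, and so is any other relative error $O(h^{1/2})$. Fix $j=w_n$ and write $\tilde w=\sigma^nw$ and $q=(w_0,\dots,w_n)$. Let $w^q\in[q]$ have a tail depending only on $j$, and let $u^q$ be a sequence beginning with $(w_n,\dots,w_0)$.

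Up to relative errors $O(h)$, we may replace $\Psi_w$ by $\Psi_{w^q}$, and $b\circ g_w^{2n}$ by a number depending only on $\tilde w$. By \eqref{coc},
\[
\sum_{k<n}\ell(\sigma^kw)=\LL(\tilde w,u^q)+(\text{a function of }q)+O(\theta^n).
\]
Also $|c_{2n}(w)|=|c_n(w^q)|\,|c_n(\tilde w)|\,a(\tilde w,u^q)$, with $a$ as in Proposition \ref{dol}. By bounded distortion, the normalizations of $\sum|c_n(\tilde w)|\delta_{\tilde w}$ and $\sum|c_n(w^q)|\delta_{u^q}$ satisfy the hypothesis of that proposition. So the moduli of the coefficients of the $\Psi_{w^q}$ have sum at most $h^{\beta-o(1)}\|b\|_{C^0}$. This proves \eqref{step}.

Apply \eqref{step} to \eqref{sup} a fixed number $k>C/\beta'$ of times, taking $R$ large in terms of $k$. With \eqref{qm} we get $\|f\|=o(\|f\|)$, a contradiction.
\end{proof}

\section{Estimates for the amplitudes}

In Sects.~6--7 we have $s_0>0$, so $\tau\to0$, and $p$ denotes a word of length $n_0$. Enlarging $n_0$ and shrinking $U_p$, we may assume that the graphs of $d\psi_w$, $w\in[p]$, over $U_p$ lie in $V$. Take $\chi_p\in C_0^\infty(U_p)$ equal to $1$ near $X_p$, and put $F_p=\chi_pf_p$. By \eqref{sup}, the $f_p$ have disjoint wave front sets in $V$. So Lemma \ref{meas} gives
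\begin{equation}\label{Fp}
\sum_p\|F_p\|^2\asymp1,\qquad\|A'F_p\|\to0
\end{equation}
for every pseudodifferential operator $A'$ of order $0$ whose symbol vanishes near $\Lambda$.

Let $\NN$ consist of a maximal $h$-separated subset of each $[p]$. By \eqref{par}, a ball of radius $th$ contains at most $C\la t\ra^d$ points of $\NN$. We now remove the factor $h^{-C}$ from \eqref{sup}.

\begin{prop}\label{amp}
We can write $F_p=\sum_{w\in\NN\cap[p]}b_w\Psi_w+O(h^\infty)$, with $b_w\in C_0^\infty(U_p)$ and
\[
S_m^2:=\sum_{w\in\NN}\|b_w\|_{C^m}^2\le C_m\quad\text{for all }m .
\]
\end{prop}

\begin{proof}
\emph{Step 1: a basis adapted to the lamination.} Work in a small coordinate cube $x=x_*+ry$, $y\in[-\pi,\pi]^d$, inside $U_p$. Fix $w_*\in[p]$ and write
\[
(\psi_w-\psi_{w_*})/h={\rm const}+\eta_w\cdot y+q_w(y),\qquad q_w(y)=O(|y|^2).
\]
Multiply the $q_w$ by a fixed function in $C_0^\infty((-\pi,\pi)^d)$ equal to $1$ on $[-2,2]^d$. By \eqref{par}, $|\eta_w-\eta_{w'}|\asymp r\dist(w,w')/h$ and $\|q_w-q_{w'}\|_{C^m}\le C_mr|\eta_w-\eta_{w'}|$. Whitney's operator extends $\eta_w\mapsto q_w$ from the compact set $Y=\{\eta_w\}$ to a bounded map $\eta\mapsto q_\eta$ on $\R^d$, with Lipschitz bounds of the same form.

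On the torus, with normalized measure, put $e_k^t=e^{i(k\cdot y+tq_k(y))}$ for $k\in\Z^d$, $0\le t\le1$. For small $r$ we have $|\nabla(q_k-q_l)|\le|k-l|/2$. Differentiating in $t$ and integrating by parts, we get
\[
|\la e^t_k,e^t_l\ra-\delta_{kl}|\le C_mr\la k-l\ra^{-m}.
\]
Fix $r$ so small that the Gram matrices satisfy $\|\mathcal G_t-I\|\le1/2$. The maps $(c_k)\mapsto\sum c_ke_k^t$ from $\ell^2$ to $L^2$ are then uniformly bounded below. For fixed $h$ they are norm continuous in $t$, by the same integration by parts, and the one at $t=0$ is onto. So all are onto, and $e_k=e^1_k$ is a Riesz basis, uniformly in $h$.

Iterated commutators of $\mathcal G_1$ with the coordinates of $k$ are bounded, hence so are those of $\mathcal G_1^{-1}$. Thus the entries of $\mathcal G_1^{-1}$ also decay rapidly off the diagonal. It follows that for $b\in C_0^\infty((-2,2)^d)$ and $m>d$, the $k$-th coefficient of $b\Psi_we^{-i\psi_{w_*}/h}$ is at most
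\begin{equation}\label{mol}
C_m\|b\|_{C^m}\la k-\eta_w\ra^{-m}.
\end{equation}

\emph{Step 2: definition of $b_w$.} Split $F_p$ by a partition of unity into finitely many pieces, each supported in $(-1,1)^d$ in such a cube. Let $c_k$ be the coefficients of a piece multiplied by $e^{-i\psi_{w_*}/h}$, and put $d_k=\la\dist(k,Y)\ra$. Sums over $k$ will include all pieces and all $p$. By \eqref{sup} and \eqref{mol},
\begin{equation}\label{tail}
\sum_{d_k>h^{-\ep}}|c_k|^2=O(h^\infty)\quad\text{for every }\ep>0 .
\end{equation}
Put $P_m^2=\sum_{d_k\le1/h}d_k^{2m}|c_k|^2$. Then $P_0\le C$ by \eqref{Fp}, and $P_m=O(h^{-\ep})$ for all $m,\ep$.

Assign to each $k$ with $d_k\le1/h$ a point $w(k)\in\NN\cap[p]$ with $|k-\eta_{w(k)}|\le Cd_k$. Multiply the expansion of the piece by a function in $C_0^\infty((-2,2)^d)$ equal to $1$ on $[-1,1]^d$. Its $k$-th term becomes $\Psi_{w(k)}$ times an amplitude of $C^m$ norm at most $C_md_k^m|c_k|$. Let $b_w$ be the sum of these amplitudes over $w(k)=w$. The Cauchy--Schwarz inequality gives
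\begin{equation}\label{SP}
S_m\le C_mP_{m+d+1}=O(h^{-\ep}).
\end{equation}

\emph{Step 3: smoothing by the dynamics.} The range of $g^n_w$ lies within $C\theta^n$ of $X_{\sigma^nw}$. So for $n$ larger than a constant $n_2$, the terms $(1-\chi_{p'})f_{p'}$ do not contribute to $\M^nf$, by \eqref{sup} and Lemma \ref{wkb}(a). Thus for $n_2\le n=O(\log\frac1h)$,
\begin{equation}\label{prop}
f_p=\sum_{w\in[p],\ \sigma^nw\in\NN}c_n(w)\,(b_{\sigma^nw}\circ g^n_w+r_w)\,\Psi_w+O(h^R).
\end{equation}
Here $|c_n(w)|\le e^{Cn}$, and each $b_{w'}$ is used at most $\kappa_0^n$ times. By \eqref{dist}, at most $e^{Cn}$ of the $\eta_w$ lie in any unit ball.

Let $T$ be the Taylor polynomial of $b=b_{\sigma^nw}$, of degree $m_1-1>d$, at a point in the range of $g_w^n$. By \eqref{contr},
\[
\|T\circ g^n_w\|_{C^m}\le C_m\|b\|_{C^{m_1}}\ \text{ for all }m,\qquad\|(b-T)\circ g^n_w\|_{C^{d+1}}\le C\theta^{m_1n}\|b\|_{C^{m_1}} .
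\]
Now use \eqref{mol} and Schur's test, and bound the $r_w$ by Lemma \ref{wkb}(a) and \eqref{SP}. We get
\[
\Big(\sum_{d_k\ge t}|c_k|^2\Big)^{1/2}\le C_me^{C_2n}\Big((t^{d+1-m}+\theta^{m_1n})S_{m_1}+h^{1/3}\Big),
\]
with $C_2$ independent of $m$ and $m_1$. Fix $m_1$ with $e^{C_2}\theta^{m_1}\le e^{-1}$. Given $M$, take $n=n_2+[M\log t]$, then $m$ large and $\ep$ small. For $1\le t\le h^{-\ep}$ the right-hand side is at most $C_Mt^{-M}(S_{m_1}+1)$.

With \eqref{tail} and \eqref{SP} this shows that $P_m\le C_m(P_{m_2}+1)$ for every $m$, where $m_2=m_1+d+1$. Finally $P_{m_2}^2\le P_0P_{2m_2}\le C(P_{m_2}+1)$. So all $P_m$ and $S_m$ are bounded.
\end{proof}

\section{The limit distribution and the case $s_0>0$}

\subsection{Choice of an unstable manifold}

For $w\in[p]$ put
\[
|F|_{w,m}=\sup\Big\{\Big|\int F\varphi/\Psi_w\Big|:\ \varphi\in C_0^\infty(U_p),\ \|\varphi\|_{C^m}\le1\Big\}.
\]
By \eqref{par} and integration by parts, for $w,w'\in[p]$,
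\begin{equation}\label{orth}
|b\Psi_{w'}|_{w,m}\le C_m\|b\|_{C^m}\la\dist(w,w')/h\ra^{-m}.
\end{equation}
The same bound and Schur's test give the Bessel inequality
\[
\sum_{w\in\NN\cap[p]}|F|^2_{w,d+1}\le C\|F\|^2 .
\]
In the other direction, pair $F_p$ with its expansion in Proposition \ref{amp}. By \eqref{Fp} and the Cauchy--Schwarz inequality,
\begin{equation}\label{low}
\sum_p\sum_{w\in\NN\cap[p]}|F_p|^2_{w,d+2}\ge c .
\end{equation}

Let $A_k$ have a symbol which vanishes near $\Lambda$ and equals $1$ outside the $1/k$-neighborhood of $\Lambda$. For $w\in\NN\cap[p]$ define
\begin{align*}
\mathcal E_w=h^d&+|F_p|_{w,d+1}^2+\sum_k2^{-k}\frac{|A_kF_p|^2_{w,d+1}}{\|A_kF_p\|^2+h}\\
&+\sum_{m,n}\ep_me^{-C_3n}\sum_{w'\in\NN}\frac{\|b_{w'}\|^2_{C^m}}{\la\dist(w',\sigma^nw)/h\ra^{d+1}} .
\end{align*}
By \eqref{dist}, for given $w'$ at most $C\kappa_0^n\la t\ra^d$ points $w\in\NN$ satisfy $\dist(w',\sigma^nw)\le th$. So $\sum_w\mathcal E_w\le C$ if $C_3$ is large and the numbers $\ep_m>0$ are small enough. Comparing with \eqref{low}, we find $p$ and $w_h\in\NN\cap[p]$ with
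\begin{equation}\label{pick}
\mathcal E_{w_h}\le Ct_h^2,\qquad t_h:=|F_p|_{w_h,d+2}.
\end{equation}

Along a subsequence, $p$ is fixed, $w_h\to w$, and $F_p/(t_h\Psi_{w_h})$ converges weakly to a distribution $v$ of order $d+1$ on $U_p$. Since bounded sets of $C^{d+2}$ are precompact in $C^{d+1}$, we have $v\ne0$. Since $t_h\ge ch^{d/2}$, errors $O(h^R)$ with large $R$ do not affect $v$.

If $\varphi\in C_0^\infty(U_p\setminus X_w)$, the graph of $d\psi_w$ over $\supp\varphi$ misses $\Lambda$. For large $k$ we can then replace $F_p$ by $A_kF_p$ in $\int F_p\varphi/\Psi_{w_h}$. By \eqref{Fp} and \eqref{pick}, the integral is $o(t_h)$. Hence
\begin{equation}\label{supp}
\emptyset\neq\supp v\subset X_w .
\end{equation}
Fix $x_0=x(w,u)\in\supp v$.

Next fix $n\ge n_2$ and divide \eqref{prop} by $t_h\Psi_{w_h}$. By \eqref{orth}, sequences $w'$ which do not share $n+1$ letters with $w_h$ contribute $O(h^\infty)$ as distributions. Order the remaining ones by $t=\dist(w',w_h)/h$. By \eqref{dist}, at most $Ce^{Cn}\la t\ra^d$ of them lie within $th$ of $w_h$. By \eqref{pick} and \eqref{dist}, $\|b_{\sigma^nw'}\|_{C^m}\le C_me^{Cn}\la t\ra^{d+1}t_h$.

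So \eqref{orth} allows us to pass to the limit term by term, and the terms $r_{w'}$ disappear. After a diagonal extraction we get, near $X_w$ and for every $n\ge n_2$,
\begin{equation}\label{rep}
v=\sum_j(\beta_j\circ g^n_w)\,e^{i\phi_j}.
\end{equation}
Here $\beta_j,\phi_j$ depend on $n$, and each $\phi_j\in\DD(w)$ is a limit of functions $(\psi_{w'}-\psi_{w_h})/h$. With $\eta_j=d\phi_j(x_0)$,
\begin{equation}\label{temper}
\|\beta_j\|_{C^m}\le C_me^{C_4n}\la\eta_j\ra^{d+1},\qquad\#\{j:|\eta_j|\le t\}\le Ce^{C_4n}\la t\ra^d,
\end{equation}
where $C_4$ does not depend on $m$.

Finally, apply Lemma \ref{por} at $x(w_h,u)$ with $r=Rh$, and let $h\to0$. For each $R=2^i$ we get a ball $O_R\subset\{|\zeta|\le R\}$ of radius $\nu R/2$, independent of $n$, such that
\begin{equation}\label{hole}
|\zeta|\ge\nu R/2\quad\text{and}\quad|\zeta-\eta_j|\ge\nu R/2\qquad\text{for all }\zeta\in O_R\text{ and all }n,j .
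\end{equation}

\subsection{Proof of Theorem \ref{main}(a) for $s_0>0$}

Put $M=2d+2$. We use the coordinates $z=\kappa(x)$ near $x_0$ given by Lemma \ref{stern} in Appendix A, with $\mathsf a=2C_4L+1$. In them each $\phi_j$ is holomorphic on a fixed complex ball, and by Cauchy's estimates $|\nabla\phi_j(z)-\eta_j|\le C|\eta_j||z|$.

For $\zeta\in O_R$ put $\xi_j=\eta_j-\zeta$. By \eqref{hole}, $\la\eta_j\ra\le C|\xi_j|$. So for a fixed small $r$,
\begin{equation}\label{nonstat}
|\nabla\phi_j(z)-\zeta-\xi_j|\le|\xi_j|/2,\qquad z\in\C^d,\ |z|\le2r .
\end{equation}

By \eqref{supp}, $\supp v$ has a relatively open and closed piece $Z$ with $0\in Z\subset\{|z|<r\}$. Take cut-offs $\chi_l\in C_0^\infty(\{|z|<r\})$, equal to $1$ near $Z$ and to $0$ near the rest of $\supp v$, with $|\partial^\alpha\chi_l|\le(Cl)^{|\alpha|}$ for $|\alpha|\le l$ (\cite[Theorem 1.4.2]{H}). The distribution $v_1=\chi_lv$ is non-zero, has compact support, and \emph{does not depend on $l$}. We claim that its Fourier transform in the variable $z$ satisfies
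\begin{equation}\label{exp}
|\hat v_1(\zeta)|\le Ce^{-cR},\qquad\zeta\in O_R .
\end{equation}

Take $l=[c_2R]$ with $c_2$ small, and use \eqref{rep} with $n=kL$. By Lemma \ref{stern} and \eqref{temper}, $\beta_j\circ g_w^n=H_j+r_j$, where $H_j$ is holomorphic and
\[
\sup|H_j|+e^{\mathsf ak}\|r_j\|_{C^M}\le Ce^{C_4n}\la\eta_j\ra^{d+1}.
\]
By \eqref{nonstat}, we can integrate by parts in the direction $\xi_j$, with bounded holomorphic coefficients. Doing this $l$ times (see \cite[Lemma 8.6.3]{H}), we get for large $R$
\[
\Big|\int\chi_lH_je^{i(\phi_j-\zeta\cdot z)}dz\Big|\le C\Big(\frac{Cl}{|\xi_j|}\Big)^l\sup|H_j|\le Ce^{-l}\frac{l^M}{|\xi_j|^{M}}\sup|H_j| .
\]
Doing it $M$ times bounds the integral with $r_j$ by $Cl^M|\xi_j|^{-M}\|r_j\|_{C^M}$. Summing over $j$ with \eqref{temper}, we get
\[
|\hat v_1(\zeta)|\le Cl^Me^{2C_4Lk}\big(e^{-l}+e^{-\mathsf ak}\big).
\]
The choice $k=[l/\mathsf a]$ gives \eqref{exp}.

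On the other hand, $\hat v_1$ is entire of exponential type and has polynomial growth on $\R^d$. Choose $\zeta_0\in\R^d$ and $y>0$ such that $|\hat v_1(\zeta_0+iye)|\ge c$ for all unit vectors $e$. Poisson's inequality in the upper half-plane gives
\[
\int_\R\frac{\log|\hat v_1(\zeta_0+te)|}{y^2+t^2}\,dt\ge-C,
\]
uniformly in $e$. Integrating over $e$, we find that $\int\log^-|\hat v_1(\zeta)|\,\la\zeta\ra^{-d-1}d\zeta<\infty$.

By \eqref{exp}, each ball $O_R$ with large $R$ contributes at least $cR\cdot R^d\cdot R^{-d-1}=c$ to this integral. By \eqref{hole}, these balls have bounded overlap. So the integral diverges, and this contradiction completes the proof of Theorem \ref{main}(a). \qed

\section{Billiards with a dominating direction}

We now assume (D) instead of (L), and $\tau\to0$. A set $X\subset\R$ is \emph{$\nu$-porous on scales $t_1$ to $t_2$} if every interval of length $t\in[t_1,t_2]$ contains an interval of length $\nu t$ which misses $X$. The fractal uncertainty principle (\cite{BD}; see \cite{Dy} for this form) says that for $X,Y\subset[-1,1]$ which are $\nu$-porous on scales $\hbar$ to $1$,
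\begin{equation}\label{fup}
\|1_X(y)1_Y(\hbar D_y)\|_{L^2(\R)\to L^2(\R)}\le C\hbar^{\beta},\qquad\beta=\beta(\nu)>0 .
\end{equation}
We identify $E^u$ with $T\Gamma$ by projection, and work in charts centered at the points of an orbit.

\begin{lem}\label{slab}
There is $\alpha_1>0$ with the following property. For $x\in X_w$ and small $t$, there is $y\in E^{uu}(x)$, $|y|\le t$, such that $X_w$ misses the slab
\[
\{x+y+v^{uu}+v^{cu}:\ |v^{uu}|\le ct,\ |v^{cu}|\le ct^{1-\alpha_1}\}.
\]
\end{lem}

\begin{proof}
Let $F_k$ be the map induced by $B^k$ on the unstable manifold, with $F_k(0)=0$. Let $\lambda_k$ be the expansion of $dF_k(0)$ on $E^{uu}$, and choose $n$ with $\lambda_n\asymp1/t$. Consider two points $y$ and $y+v$ whose images under $F_n$ have size at most $\ep$. By \eqref{contr}, their images under $F_k$ are $O(\ep\theta^{n-k})$.

Hence $\delta_k=(F_k(y+v)-F_k(y))/\lambda_k$ solves the normalized linearized equation, perturbed at step $k$ by a matrix $O(\ep\theta^{n-k})$. By (D), the unperturbed propagators are uniformly bounded, and the unperturbed solution $\delta_k^0$ is $O(|v^{uu}|+\theta^k|v^{cu}|)$. Gronwall's inequality gives
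\[
|\delta_n-\delta_n^0|\le C\ep\,(|v^{uu}|+n\theta^n|v^{cu}|).
\]
By continuity, this applies as long as the resulting bound keeps the images of size less than $\ep$.

Take first $y=0$ and $v\in E^{uu}$. For small $\ep$ we see that $F_n$ maps a segment of $E^{uu}$ of length $c\ep t$ onto a curve of diameter comparable to $\ep$. By (T), some point $y$ of the segment is mapped to distance at least $c'$ from the trapped points. Applying the estimate at this $y$, we see that $F_n(y+v)$ is not trapped if $|v^{uu}|+n\theta^n|v^{cu}|\le c''t$. Since $n\theta^n\le Ct^{\alpha_1}$, the lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}{\rm(b)}]
Choose $L$ such that $B^{-L}(\Lambda^+\cap\supp a)$ lies in the interior of $\{a=1\}$, and put $T=A\M^LA$. Then $F=Af$ satisfies $F=TF+O(h^\infty)$. Let $n=[C\log\frac1h]$ with $C$ large, and $F'=(T^*)^nF$. The factor $\cos\alpha_y/\cos\alpha_x$ in Proposition \ref{fio}(c) is a coboundary, so $\|T^n\|\le C(1+o(1))^n$. Thus
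\begin{equation}\label{pair}
\la F,F'\ra=1+o(1),\qquad\|F\|=1,\qquad\|F'\|\le h^{-o(1)} .
\end{equation}
By \eqref{sup}, $F$ is a sum of states $be^{i\psi_w/h}$ with polynomially bounded total amplitude. The proof of Lemma \ref{wkb}(b) uses only the symmetric phase $|x-y|$ and bounds on amplitudes, so it applies to $T^*$. It shows that $F'$ is such a sum of states $be^{-i\psi_u/h}$.

Let $r=h^{1/2-\ep}$. Take a quadratic partition of unity $\sum a_j^2=1$ near $\supp a$, adapted to balls of radius $r$ with bounded overlap. With $F_j=\Op(a_j)F$ and $F'_j=\Op(a_j)F'$, the Weyl calculus gives
\[
\la F,F'\ra=\sum_j\la F_j,F_j'\ra+O(h^{2\ep})\|F'\|,\qquad\sum\|F_j\|^2\le C,\qquad\sum\|F_j'\|^2\le C\|F'\|^2 .
\]
A term is negligible unless its ball is within $O(r)$ of both $\Lambda^+$ and $\Lambda^-$, and hence of some $\rho\in\Lambda$. Take affine symplectic coordinates $(y,\eta)$ centered at $\rho$, with
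\[
E^u=\{\eta=0\},\qquad E^s=\{y=0\},\qquad E^{uu}=\R\partial_{y_1},\qquad E^{cu}=E^u\cap\{y_1=0\},
\]
and apply the corresponding metaplectic operator. By duality, the weakly contracted part of $E^s$ is $E^s\cap\{\eta_1=0\}$.

Let $X$ be the set of values of $y_1$ on $\Lambda^-$, and $Y$ the set of values of $\eta_1$ on $\Lambda^+$, within distance $Cr$ of $\rho$. The bundles of a dominated splitting are H\"older continuous, say with exponent $\alpha_0\le1$. So in this ball $y$ varies by $O(r^{1+\alpha_0})$ along each stable manifold. Likewise $y_1$ varies by $O(r^{1+\alpha_0})$ along the long directions of each slab of Lemma \ref{slab} in $W^u(\rho)$. Consequently, for a small $\alpha>0$, the set $X$ is $\nu$-porous on scales $r^{1+\alpha}$ to $r$. By time reversal, so is $Y$. Fix $\ep$ so small that $r^{1+\alpha}\le h/r$.

Each state in $F$ contributes to $F_j$ a function $\tilde b(y)e^{i\psi(y)/h}$. Here $\tilde b$ is a symbol at scale $r$ concentrated in $|y|\le Cr$, and $\psi''=O(r^{\alpha_0})$. Since $r^{2+\alpha_0}\le h$, the non-linear part of $\psi$ can be absorbed in $\tilde b$. So for any $\ep'>0$, the semiclassical Fourier transform of $F_j$ is negligible unless $\eta_1$ is within $h^{1-\ep'}/r$ of $Y$. In the same way, $F'_j$ is negligible unless $y_1$ is within $h^{1-\ep'}/r$ of $X$.

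Each of these two neighborhoods is a union of $O(h^{-\ep'})$ sets porous on scales $h/r$ to $r$. Rescale and apply \eqref{fup} with $\hbar\asymp h^{2\ep}$. Up to negligible terms, this gives
\[
|\la F_j,F'_j\ra|\le Ch^{2\ep\beta-2\ep'}\|F_j\|\,\|F'_j\| .
\]
Taking $\ep'=\ep\beta/2$ and summing over $j$, we get $\la F,F'\ra=o(1)$, contrary to \eqref{pair}.
\end{proof}

\section{Appendix A: Analytic coordinates on an unstable manifold}

The obstacles are only smooth, whereas \eqref{exp} needs analytic phases. These are supplied by a version of Sternberg's conjugacy along an orbit. Assume (L), and fix $L$ with $\|dg^L_w\|\le1/8$ for all $w$.

\begin{lem}\label{stern}
Let $x_0\in X_w$, $M\ge1$ and $\mathsf a>0$. There are $m$, $r_0>0$ and $C^{2M}$ coordinates $z=\kappa(x)$ near $x_0$, with $\kappa(x_0)=0$ and $d\kappa(x_0)=I$, in which the following holds on $\{|z|<r_0\}$.

{\rm(a)} Each $\phi\in\DD(w)$ extends holomorphically, and $|\phi-\phi(0)|\le C|d\phi(x_0)|$.

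{\rm(b)} For smooth $\beta$ and $k\ge1$, we have $\beta\circ g_w^{kL}=H+r$, where $H$ is holomorphic and $\sup|H|+e^{\mathsf ak}\|r\|_{C^M}\le C\|\beta\|_{C^{m+1}}$.
\end{lem}

\begin{proof}
In normal coordinates centered at the points $g_w^{kL}(x_0)$, write $g^{kL}_w=G^k=G_k\circ\dots\circ G_1$. Then $G_k(0)=0$, $\|dG_k\|\le1/4$ and $\|dG_k(0)^{-1}\|\le\lambda_1$ for some $\lambda_1$. Let $P_k$ be the Taylor polynomial of $G_k$ of degree $m\ge4M$, and $P^k=P_k\circ\dots\circ P_1$. On a small complex ball, depending on $m$, we have $|P_k(z)|\le|z|/2$. There the local inverses $P_k^{-1}$ are $2\lambda_1$-Lipschitz, and their $C^{4M}$ norms are bounded independently of $m$.

Put $\kappa_{j,k}=P_{j+1}^{-1}\circ\dots\circ P_k^{-1}\circ G^k$. By induction on $k$,
\[
|\kappa_{j,k+1}(x)-\kappa_{j,k}(x)|\le C(2\lambda_1)^{k-j}(4^{-k}|x|)^{m+1}.
\]
For large $m$ this is summable, and it keeps the compositions defined for small $x$. So $\kappa=\lim\kappa_{0,k}$ exists, and $|P^j\circ\kappa-G^j|\le C(4^{-j}|x|)^{m+1}$. The $C^{4M}$ norm of $\kappa_{0,k}$ grows at an exponential rate independent of $m$. By interpolation, $\kappa\in C^{2M}$ if $m$ is large.

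(a) Let $T_k$ be the Taylor polynomial of degree $m$ of the function $\phi^{(kL)}$ in \eqref{past}, normalized to vanish at $0$. For large $m$ we have $\phi-\phi(x_0)=\lim T_k\circ P^k\circ\kappa$. The polynomial $T_{k+1}\circ P_{k+1}-T_k$ vanishes to order $m+1$, and its coefficients are $O(\lambda^{kL}|d\phi(x_0)|)$. Hence on the complex ball
\[
|T_{k+1}\circ P^{k+1}-T_k\circ P^k|\le C\lambda^{kL}2^{-km}|d\phi(x_0)|,
\]
which is summable.

(b) Let $T$ be the Taylor polynomial of $\beta$ of degree $m$, and $H=T\circ P^k$. Then $|r|\le C2^{-km}\|\beta\|_{C^{m+1}}$. By \eqref{contr} and Cauchy's estimates, $\|r\|_{C^{2M}}\le C\|\beta\|_{C^{m+1}}$ on a smaller ball. It remains to interpolate and take $2^{m/2}\ge e^{\mathsf a}$.
\end{proof}

\section{Appendix B: Examples with $s_0>0$}

We start in the $(t,y)$-plane. Take $k$ large, and put $\vartheta=k^{-1/k}$ and $b=\vartheta+\vartheta^{-1}-2$. Then take $\ep$ small and $l$ large. Let the boundaries of $K_1,K_2$ and $K_3$ contain the arcs
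\[
t=-\frac{b(y\mp1)^2}{8l}\quad(2\ep\le\pm y\le2)\qquad\text{and}\qquad t=l+\frac{y^2}{l^2}\quad(|y|\le3).
\]
Complete them to strictly convex bodies of thickness $O(1/l)$ in $t$, lying in $\{\ep\le\pm y\le3\}$ and $\{|y|\le4\}$ respectively. Then (H) holds for large $l$.

Consider rays which visit $K_3$ at every second reflection, and let $\varsigma_n=\pm1$ record the other obstacles. As $l\to\infty$, the reflection law for the heights $y_n$ on the first two arcs tends to
\[
y_{n+1}-2y_n+y_{n-1}=b(y_n-\varsigma_n).
\]
Its multiplier is $1/\vartheta$, and its bounded solution is $y_n=\frac{1-\vartheta}{1+\vartheta}\sum_j\vartheta^{|j|}\varsigma_{n+j}$. If all runs of equal signs have length at least $k$, then
\[
1\ge\varsigma_ny_n\ge(1-\vartheta-2\vartheta^k)/(1+\vartheta)>0 .
\]
By the implicit function theorem, the true rays with these itineraries reflect on the arcs. These sign sequences have entropy $-\log x$, where $x^k+x=1$. It is asymptotic to $k^{-1}\log k=|\log\vartheta|$, so it exceeds $0.9|\log\vartheta|$ for large $k$.

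Now extend the bodies to strictly convex bodies in $\R^N$, close to the plane and symmetric about it. Give them transversal curvatures equal to $\varkappa$ times the planar curvature, where $\varkappa>0$ is a function on the planar boundary. By symmetry, all trapped rays lie in the plane.

If $\varkappa$ is a small constant, the transversal expansion rates are uniformly small. Then (D) holds. The entropy found above exceeds half the sum of the expansion exponents, so $s_0>0$.

Next let $N=3$. Take $\varkappa=0.6$ where the normal is almost parallel to the $t$-axis, and $\varkappa=1.5$ where it makes an angle greater than $0.1$ with that axis. Up to $o(1)$ as $l\to\infty$, a trapped reflection has either angle of incidence $\alpha=0$, or $\alpha=\pi/4$ and $\varkappa=1.5$. At a reflection, the jumps of the transversal and planar curvatures $\mu_\perp,\mu$ of an unstable front have ratio $\varkappa\cos^2\alpha\in[0.55,1.8]$. Free flight moves $\mu_\perp/\mu$ towards $1$, so this ratio stays in the same interval. For a flight of length $T$, each of the expansion factors $1+T\mu$ and $1+T\mu_\perp$ is then uniformly smaller than the square of the other. This gives \eqref{pinch}, and hence (L).

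On the rays considered above, the transversal multiplier is that of the recurrence with $0.6\,b$ in place of $b$. Its logarithm is asymptotic to $\sqrt{0.6}\,|\log\vartheta|$. Since $(1+\sqrt{0.6})/2<0.9$, we again have $s_0>0$.

Conditions (H), (D), \eqref{pinch} and $s_0>0$ all persist under small smooth perturbations of $K$.

\end{document}
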